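\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\perf}{perf}
\newcommand{\F}{\mathbb{F}}
\newcommand{\gauss}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\def\Z#1{{\bf Z}(#1)}
\def\cent#1#2{{\bf C}_{#1}(#2)}

\begin{document}

\title{On the asymptotic enumeration of finite perfect groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In $1989$ Holt placed the number of perfect groups of order at most $n$ between $n^{(1/108+o(1))\log_2^2n}$ and $n^{(1/48+o(1))\log_2^2n}$. We show that the correct constant is $1/108$, and we give an asymptotic formula for the number itself. The formula comes from a structure theorem: almost every finite perfect group is a central extension of some $\F_4^{2a}\rtimes\SL_2(4)$ and has no outer automorphisms.
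\end{abstract}

\maketitle

\section{Introduction}
Throughout, groups and modules are finite, groups are counted up to isomorphism, and logarithms are to base $2$. A group is \textbf{\textit{perfect}} if it equals its derived subgroup, and $\perf(n)$ denotes the number of perfect groups of order at most $n$. We call a group \textbf{\textit{rigid}} if all its automorphisms are inner. The basic estimate for $\perf(n)$ is due to Holt.

\begin{theorem}[\cite{Holt}]\label{thm:holt}
There is a constant $c$ such that, for large $n$,
$$n^{(\log n)^2/108-c\log n}\le\perf(n)\le n^{(\log n)^2/48+\log n}.$$
\end{theorem}

This leaves the leading term of $\log\perf(n)$ undetermined. We know of no later improvement, although the perfect groups have been listed up to order two million~\cite{HP,Hulpke}.

For arbitrary groups much more is known. The leading term was found by Higman~\cite{Higman} and Sims~\cite{Sims} for $p$-groups, and by Pyber~\cite{Pyber} in general. Recently Su and Xia~\cite{SuXia} proved that almost all groups are $2$-groups of class two; see also Li and Qiao~\cite{LiQiao}. Perfect groups are so rare that they lie deep inside the error terms of these results.

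Let $T:=\SL_2(4)\cong A_5$, let $M:=\F_4^2$ be its natural module, and put
$$E_a:=M^a\rtimes T,\qquad m:=\lfloor\log(n/60)\rfloor.$$
The central extensions of the groups $E_a$ are numerous enough to give the lower bound in Theorem~\ref{thm:holt}. A perfect group $G$ can fail to be a rigid member of this family in three ways.
\begin{enumerate}
\item The group $G$ is a central extension of $E_a$, but an outer automorphism of $E_a$ lifts to $G$ (Section~\ref{sec:aut}).
\item The chief factors of $G$ are far from those of a central extension of $E_a$ (Section~\ref{sec:chief}).
\item The chief factors are nearly the right ones, but the kernel of $G\to E_a$ is not central (Section~\ref{sec:centre}).
\end{enumerate}
We show that each of these is rare.

\begin{theorem}\label{thm:structure}
There is a constant $c>0$ such that all but a proportion $O(2^{-cm^2})$ of the perfect groups $G$ of order at most $n$ have the following properties: $|G|=60\cdot2^m$, the centre $\Z G$ is an elementary abelian $2$-group, $G/\Z G\cong E_a$ for some $a$, and $G$ is rigid.
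\end{theorem}

In particular, $A_5$ is the only non-abelian composition factor of almost every perfect group. The groups in Theorem~\ref{thm:structure} can be counted accurately. Write $\gauss Dz$ for the number of $z$-dimensional subspaces of $\F_2^D$.

\begin{theorem}\label{thm:count}
There is a constant $c>0$ such that
$$\perf(n)=\bigl(1+O(2^{-cm^2})\bigr)\sum_{1\le a\le m/4}\frac{1}{2^{2a+1}|\GL_a(4)|}\gauss{a^2+a+1}{m-4a}.$$
In particular, $\log\perf(n)=m^3/108-m^2/9+O(m)$.
\end{theorem}

Our model for rigidity is Spiga's treatment of automorphisms in the enumeration of Cayley graphs~\cite{Spiga}. He counts invariant objects through fixed points, shows that invariance loses a definite part of the exponent outside an explicit list of cases, and sums this loss over all automorphisms. We use this idea, in linear form, in Proposition~\ref{prop:rigid}. A similar dichotomy appears in Lemmas~\ref{l:forms} and~\ref{l:cost}, where the invariant objects are trilinear forms on chief factors, and the exceptional case is $\SL_2(4)$ acting on $M$.

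We have some further debts. The use of $2$-groups extended by $A_5$, and of the cohomology of chief factors, goes back to Holt~\cite{Holt}. Passing to a subgroup with few generators that contains all the commutators is an idea of Sims~\cite{Sims}. Orbit counting on subspaces was applied to $p$-groups by Helleloid and Martin~\cite{HM}, and the parameter $\nu$ of Section~\ref{sec:aut} is familiar from~\cite{LiSh}. Our proofs depend on the classification of finite simple groups through (A)--(C) below.

\section{Modules}\label{sec:modules}
\begin{definition}
Put $L:=\log n$. The \emph{length} of a group or module $X$ is $\ell(X):=\log|X|$. We write $d(G)$ for the least number of generators of $G$, $U^G$ for the fixed points of $G$ on a module $U$, and $h^i(G,U):=\ell(H^i(G,U))$. A simple module of characteristic $p$ has \emph{type} $(e,f)$ if its endomorphism field has order $p^e$ and it has dimension $f$ over that field. Other dimensions, and tensor products, are over the prime field unless we say otherwise. Implied constants are absolute, and $o(\cdot)$ refers to $n\to\infty$, uniformly in the groups involved.
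\end{definition}

Recall that $h^1(G,U)\le d(G)\ell(U)$ and that $h^i(G,-)$ is subadditive on short exact sequences. For $N\unlhd G$, the Lyndon--Hochschild--Serre spectral sequence gives
\begin{equation}\label{eq:lhs}
h^i(G,U)\le\sum_{j=0}^ih^j\bigl(G/N,H^{i-j}(N,U)\bigr).
\end{equation}
We quote the following results.
\begin{enumerate}
\item[(A)] There are at most $2^{O(d\ell^2)}$ groups $R$ with $d(R)\le d$ and $\ell(R)\le\ell$. Each has a profinite presentation with $O(d\ell)$ relations, so $h^2(R,U)=O(d\ell)\ell(U)$ for every $R$-module $U$. See~\cite{Lub} and~\cite[Chapter~2]{LuSe}.
\item[(B)] A primitive permutation group of degree $x\ge3$ is generated by $O(\log x/\sqrt{\log\log x})$ elements~\cite{LMM}. Applying this to affine groups, a group with a faithful simple module of order at most $n$ is generated by $o(L)$ elements.
\item[(C)] A non-abelian simple group and its Schur multiplier are both $2$-generated, and at most two simple groups have any given order.
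\end{enumerate}

We also need some standard facts about $T$ (see~\cite{Alperin,Bell}). The simple $\F_2T$-modules are $\F_2$, the module $M$ of type $(2,2)$, and the projective Steinberg module $P$ of type $(1,4)$. All three are self-dual. The Schur multiplier of $T$ has order $2$, $h^1(T,M)=2$ and $h^2(T,M)=0$. The module $M\otimes M$ is the direct sum of $P^2$ and a module with head $\F_2^2$, heart $M$ and socle $\F_2^2$. The $T$-invariant trilinear forms on
\begin{equation}\label{eq:A5}
(M,M,M),\quad(M,M,P),\quad(M,P,P),\quad(P,P,P)\qquad\text{have dimensions}\qquad0,\ 2,\ 0,\ 1.
\end{equation}
The last three values can be read off from Brauer characters, because $P$ is projective.

\begin{lemma}\label{l:forms}
Let $G$ be perfect and let $X_1,X_2,X_3$ be simple $\F_pG$-modules, not all trivial. Write the length of the space of $G$-invariant trilinear forms on $X_1\times X_2\times X_3$ as $w\,\ell(X_1)\ell(X_2)\ell(X_3)$.
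\begin{enumerate}
\item If some $X_i$ has type $(e,f)$, then $w\le1/(ef^2\log^2p)$.
\item If $p$ is odd, then $w\le1/20$.
\item If $p=2$ and no $X_i$ is trivial, then $w\le1/24$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $X_1$ has type $(e,f)$, then $\Hom_G(X_2\otimes X_3,X_1^*)$ has dimension at most $e\dim(X_2\otimes X_3)/\dim X_1$. This gives~(1). A non-trivial simple module of a perfect group has $f\ge2$, and for $p\le3$ it does not have type $(1,2)$. Since $8\log^23>20$ and $4\log^25>20$, part~(2) follows.

Suppose that~(3) fails. By~(1), the type $(e_i,f_i)$ of $X_i$ satisfies $e_if_i^2\le23$ for each $i$. From the known subgroups of $\SL_2(2^e)$, $\SL_3(4)$ and $\GL_4(2)\cong A_8$ (see~\cite{Atlas}), the group $G/N_i$ induced on $X_i$ is one of
$$\SL_2(2^e)\text{ in type }(e,2),\quad\SL_3(2)\text{ in type }(1,3),\quad3.A_6\text{ or }\SL_3(4)\text{ in type }(2,3),\quad A_5,\dots,A_8\text{ in type }(1,4).$$
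Let $K_i/N_i$ be the centre of this quasisimple group. As $X_1^*$ is a quotient of $X_2\otimes X_3$, we have $[N_2,N_3]\le N_2\cap N_3\le K_1$. Since $G/K_1$ is non-abelian simple, $K_1$ contains $N_2$ or $N_3$, and so equals $K_2$ or $K_3$. By symmetry $K_1=K_2=K_3$. Put $S:=G/K_1$.

\smallskip
\noindent\textsc{Case 1: }some $G/N_i$ has non-trivial centre.

\noindent Here $S$ is $A_6$ or $\mathrm{PSL}_3(4)$, so $e_if_i^2\ge16$ for every $i$. Take $g\in K_1$ acting non-trivially on some $X_i$. On each of the three modules, $g$ acts trivially or as a scalar of order $3$. As $w>0$, the latter holds for at least two of them, say $X_2$ and $X_3$. The fixed space and the commutator space of $g$ on $X_2\otimes X_3$ are submodules of half the dimension. According to the action of $g$ on $X_1$, one of them is killed by every homomorphism to $X_1^*$. The argument for~(1) now gives $w\le1/32$.

\smallskip
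In the remaining cases $G$ acts through $S$ on all three modules.

\smallskip
\noindent\textsc{Case 2: }$S$ is one of $A_5,\dots,A_8$.

\noindent Each $X_i$ has dimension $4$, so it restricts to a subgroup $A_5$ as $M$ or $P$. By~\eqref{eq:A5}, $w\le1/32$.

\smallskip
\noindent\textsc{Case 3: }$S=\SL_2(2^e)$ with $e\ge3$.

\noindent Over $\overline{\F}_2$, each $X_i$ is a sum of Frobenius twists of the natural module. The tensor product of two twists is either simple of dimension $4$ or uniserial with trivial head~\cite{Alperin}. Hence $w=0$.

\smallskip
\noindent\textsc{Case 4: }$S=\SL_3(2)$.

\noindent We may assume $X_1\cong X_2$. The composition factors of $X_1\otimes X_1$ are $X_1^*,X_1,X_1^*$. So if $X_3\cong X_1^*$, there is at most one non-zero invariant form. The same holds if $X_3\cong X_1$, because an invariant form is constant on ordered bases, and the tensors of ordered bases span $X_1^{\otimes3}$. Hence $w\le1/27$.

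\smallskip
Each case contradicts $w>1/24$.
\end{proof}

\begin{lemma}\label{l:H1}
Let $A$ and $B$ be simple $\F_pR$-modules, where $|R|,|A|,|B|\le n$, and let $U$ be a direct summand of $\Hom(A,B)$. Then
$$h^1(R,U)\le\sum_X\ell(\Hom_R(X,U))+o(L)\ell(A)\ell(B),$$
where $X$ runs over the factors of a chief series of $R$ that are $p$-groups.
\end{lemma}
\begin{proof}
Let $K$ be the kernel of $R$ on $A\oplus B$. The length of $\Hom_R(K,U)$ is at most the displayed sum. So, by~\eqref{eq:lhs}, it suffices to show that $h^1(R,U)=o(L)\ell(A)\ell(B)$ when $K=1$ and $U=\Hom(A,B)$. By duality we may assume $\ell(A)\ge\ell(B)$.

The group $R_0:=\cent RA$ is faithful on $B$. If $\ell(R_0)\le L^{2/3}$, then $d(R)=o(L)$ by~(B), and we are done. Otherwise $\ell(B)^2>L^{2/3}$ and $B^{R_0}=0$. Then $H^1(R,U)$ embeds in $\Hom_R(A,H^1(R_0,B))$. As $A$ is generated by one element, $h^1(R,U)\le h^1(R_0,B)\le L\ell(B)\le L^{2/3}\ell(A)\ell(B)$.
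\end{proof}

\section{Central extensions and their automorphisms}\label{sec:aut}
\begin{definition}\label{def:e}
For a perfect group $Q$ with trivial centre, let $\mathbf e(Q,z)$ be the number of perfect groups $G$ with $G/\Z G\cong Q$ and $\Z G\cong C_2^z$. Put $D_a:=a^2+a+1$. For a linear map $g$, let $\nu(g)$ be the codimension of its largest eigenspace over the algebraic closure.
\end{definition}

By the theory of universal central extensions, the perfect groups $G$ with $G/\Z G\cong Q$ correspond to the $\Out(Q)$-orbits on subgroups of the Schur multiplier $H_2(Q)$. The quotient by the subgroup is $\Z G$, and its stabiliser is $\Out(G)$. Also $H^2(Q,Y)=\Hom(H_2(Q),Y)$ for every trivial module $Y$. Thus $\mathbf e(Q,z)$ counts the $\Out(Q)$-orbits on $z$-dimensional subspaces of $H^2(Q,\F_2)$, and the rigid groups correspond to the regular orbits. We shall use the estimate $2^{z(D-z)}\le\gauss Dz\le4\cdot2^{z(D-z)}$.

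Write $V:=M^a$ and $X:=\Hom_T(V,M)\cong\F_4^a$. Restriction to $V$ maps $\Aut(E_a)$ onto the normaliser of $T$ in $\GL(V)$, with kernel the group of cocycles $T\to V$. Hence there is an exact sequence
\begin{equation}\label{eq:out}
1\to H^1(T,V)\to\Out(E_a)\to\Gamma\mathrm L(X)\to1,\qquad\text{and}\qquad|\Out(E_a)|=2^{2a+1}|\GL_a(4)|.
\end{equation}
Let $\langle\ ,\ \rangle$ be the determinant form on $M$, and let $\Tr:\F_4\to\F_2$ be the trace.

\begin{lemma}\label{l:Ea}
Let $a\ge1$.
\begin{enumerate}
\item We have $h^2(E_a,\F_2)=D_a$. Restriction to $V$ maps $H^2(E_a,\F_2)$ onto the space $\mathcal Q\cong\Lambda^2_{\F_4}X$ of $T$-invariant quadratic forms on $V$.
\item We have $h^1(E_a,M)=2a+2$, $h^1(E_a,P)=0$, $h^2(E_a,M)=O(a)$ and $h^2(E_a,P)\le a^2+O(a)$.
\item The multiplier $H_2(E_a)$ is a $2$-group of length at most $a^2+O(a)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $H^2(V,\F_2)$ is the space of quadratic forms on $V$. As $T$ is transitive on $M\setminus\{0\}$, it preserves no non-zero quadratic form on $M$. So $\mathcal Q$ consists of the forms $\sum_{i<j}\Tr(\lambda_{ij}\langle v_i,v_j\rangle)$ with $\lambda_{ij}\in\F_4$. Such a form comes from the $T$-invariant cocycle $\sum_{i<j}\Tr(\lambda_{ij}\langle v_i,w_j\rangle)$, so its class extends to $E_a$. As $E_a$ splits over $V$, the terms $H^2(T,\F_2)$ and $H^1(T,V^*)$ also survive in the spectral sequence. Thus $h^2(E_a,\F_2)=1+2a+a(a-1)$.

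For a $T$-module $B$ over $\F_2$ there is an exact sequence $0\to\Hom(V,B)\to H^2(V,B)\to\Hom(\Lambda^2V,B)$. The module $\Lambda^2V$ is the sum of $a$ copies of $\Lambda^2M$ and $\binom a2$ copies of $M\otimes M$. Now~(2) follows from~\eqref{eq:lhs} and the facts about $T$. In the same way, $H_2(E_a)$ is built from sections of $H_2(T)$, $H_1(T,V)$ and $(\Lambda^2V)_T$, which gives~(3).
\end{proof}

\begin{lemma}\label{l:wedge}
If $g$ is an invertible linear map of an $a$-dimensional space $W$, with $a\ge2$, then $\nu(\Lambda^2g)\ge(a-2)\nu(g)/8$.
\end{lemma}
\begin{proof}
Work over the algebraic closure. Choose $U$ maximal subject to $U\cap Ug=0$, and put $k:=\dim U$ and $S:=U\oplus Ug$. By maximality, each $x\notin S$ satisfies $xg\equiv\lambda_xx\pmod S$ for some scalar $\lambda_x$. If $\dim W/S\ge2$, then comparing $x$, $x'$ and $x+x'$ shows that $\lambda_x$ is a constant $\lambda$. So $W(g-\lambda)\le S$ and $\nu(g)\le2k$. This inequality is obvious if $\dim W/S\le1$.

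Let $U'$ be a complement to $S$ and let $Y:=U\wedge(U+U')$. Then $Yg\le Ug\wedge W$, which meets $Y$ trivially. So $Y$ contains no eigenvector, and $\nu(\Lambda^2g)\ge\binom k2+k(a-2k)\ge k(a-2)/4$.
\end{proof}

\begin{proposition}\label{prop:rigid}
If $a\le z\le3a$, then
$$\mathbf e(E_a,z)=\bigl(1+O(2^{-a^2/9})\bigr)\frac1{|\Out(E_a)|}\gauss{D_a}z,$$
and all but a proportion $O(2^{-a^2/9})$ of the groups counted are rigid.
\end{proposition}
\begin{proof}
We may assume that $a$ is large. Note that for $s<d/2$ there are at most $q^{2ds+1}$ elements $g\in\GL_d(q)$ with $\nu(g)\le s$, because the dominant eigenvalue then lies in $\F_q$.

Let $1\ne\varphi\in\Out(E_a)$ have image $\bar\varphi\in\Gamma\mathrm L(X)$. We estimate $\nu(\varphi)$ for the action on $H:=H^2(E_a,\F_2)$. Over $\overline{\F}_2$, the quotient $\mathcal Q$ of $H$ is the sum of $\Lambda^2X$ and its Frobenius twist.

\smallskip
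\noindent\textsc{Case 1: }$\bar\varphi$ is not linear, or is a non-identity scalar.

\noindent Then $\varphi$ interchanges the two summands or acts on them by different scalars. Hence $\nu(\varphi)\ge\binom a2$.

\smallskip
\noindent\textsc{Case 2: }$\bar\varphi$ is linear and not scalar.

\noindent By Lemma~\ref{l:wedge}, $\nu(\varphi)\ge(a-2)\nu(\bar\varphi)/8$.

\smallskip
\noindent\textsc{Case 3: }$\bar\varphi=1$.

\noindent Now $\varphi$ fixes $V$ pointwise and sends $t\in T$ to $t\xi(t)$, for a cocycle $\xi=(\xi_1,\dots,\xi_a)$. We may assume that $\xi_1$ is not a coboundary. Consider a class in $H$ whose quadratic form is $\Tr\langle v_1,\sum_{j\ge2}\lambda_jv_j\rangle\ne0$, and let $b$ be the polarisation of this form.

Suppose that $\varphi$ fixes the class. Then $\varphi$ lifts to the extension, and the lift multiplies a preimage of $v\in V$ by $f(v)$, for some $f\in V^*$. Applying the lift to the conjugate of this preimage by $t$ gives $b(v^t,\xi(t))=f(v^t)+f(v)$. So $\xi$ becomes a coboundary in $V^*$. Since $V^*$ is semisimple, $\xi$ is a coboundary modulo the radical of $b$. This is absurd, as $v_1=0$ on that radical. Thus $\varphi-1$ has rank at least $2(a-1)$. As $\varphi$ is an involution, $\nu(\varphi)\ge2(a-1)$.

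\smallskip
It follows that always $\nu(\varphi)\ge(a-2)/8$, and that only $2^{O(a)}$ elements have $\nu(\varphi)\le13a$.

Let $\beta\in\GL_z(2)$, and let $\kappa(\varphi,\beta)$ be the codimension of the fixed space of $(\varphi,\beta)$ on $\Hom(\F_2^z,H)$. Putting either $\beta$ or $\varphi$ in triangular form, we see that $\kappa(\varphi,\beta)\ge\max\{z\nu(\varphi),D_a\nu(\beta)\}$. There are at most $2^{12a^2}$ pairs $(\varphi,\beta)$. Only $2^{O(a)}$ of them have $\kappa\le13a^2$, and all have $\kappa\ge a(a-2)/8$.

Let $\Sigma$ be the sum, over $\varphi\ne1$, of the number of $\varphi$-invariant $z$-dimensional subspaces of $H$. Each ordered basis of such a subspace is fixed by some $(\varphi,\beta)$. Therefore
$$\Sigma\le\frac{2^{zD_a}}{|\GL_z(2)|}\sum_{\varphi\ne1}\sum_\beta2^{-\kappa(\varphi,\beta)}=O(2^{-a^2/9})\gauss{D_a}z.$$
The number of orbits is $(\gauss{D_a}z+\Sigma)/|\Out(E_a)|$, and each non-regular orbit contributes at least $|\Out(E_a)|/2$ to $\Sigma$.
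\end{proof}

\section{Chief series}\label{sec:chief}
\begin{definition}
Let $B_1,\dots,B_r$ be the factors of a chief series of $G$, listed from the top, and let $Q_k$ be the quotient with factors $B_1,\dots,B_k$. The \emph{cost} of the series is $\sum h^2(Q_{k-1},B_k)$, summed over the abelian factors $B_k$. A factor is \emph{trivial} if it is trivial as a module.
\end{definition}

\begin{lemma}\label{l:cost}
Every chief series of a perfect group $G$ of order at most $n$ has cost at most $(1/108+o(1))L^3$. If the cost is $(1/108-o(1))L^3$, then $L/3+o(L)$ factors have order $2$, and $L/6+o(L)$ factors are isomorphic to a single module of characteristic $2$ and type $(2,2)$.
\end{lemma}
\begin{proof}
Fix a factor $B=B_k$ that is a $p$-group, and put $Q:=Q_{k-1}$ and $C:=\cent QB$. Projecting the given series to $Q/C$ and intersecting it with $C$, we obtain a chief series of $Q$ through $C$. It has the same factors, and those inside $C$ keep their order. By~(A) and~(B), $h^2(Q/C,B)=o(L^2)\ell(B)$.

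Now apply~\eqref{eq:lhs} to each factor $A$ inside $C$ in turn. The length of $H^2(A,B)^Q$ is $O(\ell(A)\ell(B))$. For non-abelian $A$ this follows from~(C). For abelian $A$ it holds because the modules $A$ and $\Lambda^2A$ are generated by at most $1$ and $\dim A$ elements. Writing $R_A$ for the quotient of $Q$ immediately above $A$, we obtain
\begin{equation}\label{eq:step}
h^2(Q,B)\le\sum_Ah^1\bigl(R_A,\Hom(A,B)\bigr)+o(L^2)\ell(B),
\end{equation}
where $A$ runs over the factors inside $C$ that are $p$-groups.

Apply Lemma~\ref{l:H1} to each term. Up to $o(L^3)$, the cost is at most a sum of terms $\ell(\Hom_G(X\otimes A,B))$, with $X$ a factor of $R_A$. Each set of three factors of equal characteristic occurs at most once, with $B$ its lowest member. Since $H^1(R_A,\F_p)=0$, two kinds of terms may be omitted.
\begin{itemize}
\item[(i)] Those with $A$ and $B$ both trivial.
\item[(ii)] Those with $X$ trivial and $A\cong B$ of order $8$. Here $\Hom(A,B)=\F_2\oplus U$ with $U^G=0$, and we apply Lemma~\ref{l:H1} to $U$.
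\end{itemize}
If the factors of odd order have total length $s$, then by Lemma~\ref{l:forms}(2) they contribute at most $s^3/120$.

Now let $p=2$. Let $t$ be the number of trivial factors and $u$ the total length of the non-trivial ones. Write $u=\sum_cu_c+v$, where $u_c$ is the total length of the factors in the isomorphism class $c$ of type $(2,2)$. A triple with a trivial member contributes only if the other two members are non-trivial and are isomorphic or dual to each other. Fix a trivial factor $Z$, and use Lemma~\ref{l:forms}(1) on the triples containing $Z$.
\begin{itemize}
\item The class $c$ contributes at most $u_c^2/16$.
\item The factors with $ef^2\ge12$, of total length $v_1$, contribute at most $v_1^2/24$.
\item The remaining factors, of total length $v_2$, have type $(1,3)$ and are not self-dual. When $B$ is one of them, $Q/C\cong\SL_3(2)$, so no abelian factors were reordered. By~(ii), a contributing pair consists of two dual factors above $Z$, or of two isomorphic factors on opposite sides of $Z$. These pairs form a bipartite graph, so they contribute at most $v_2^2/36$.
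\end{itemize}
By Lemma~\ref{l:forms}(3) and~\eqref{eq:A5}, the triples with no trivial member contribute at most $(u^3-\sum u_c^3)/144$. So the total for $p=2$ is at most
$$F:=\frac t{16}\sum_cu_c^2+\frac{tv^2}{24}+\frac1{144}\Bigl(u^3-\sum_cu_c^3\Bigr).$$
We may assume $u>0$. Put $\theta:=\sum_c(u_c/u)^3$. As $3x^2-x^3\le2x$ on $[0,1]$, we have $3\sum u_c^2+2v^2\le(2+\theta)u^2$. Hence
$$F\le\theta\,\frac{tu^2}{16}+(1-\theta)\Bigl(\frac{tu^2}{24}+\frac{u^3}{144}\Bigr)\le\Bigl(\frac\theta{108}+\frac{2(1-\theta)}{225}\Bigr)(t+u)^3,$$
the two maxima being attained at $u=2t$ and at $u=4t$ respectively. Since $s+t+u\le L$ and $2/225<1/108$, the bound follows. Asymptotic equality forces $t+u=L-o(L)$, $u=2t+o(L)$ and $\theta=1-o(1)$. The last condition gives $\max_cu_c=u-o(L)$.
\end{proof}

\begin{definition}\label{def:typical}
Fix a small constant $\gamma>0$. From now on $n$ is large in terms of $\gamma$, but implied constants do not depend on $\gamma$. A perfect group $G$ of order at most $n$ is \emph{typical}, with parameter $a$, if it has normal subgroups $N\le K\le C$ such that:
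\begin{enumerate}
\item $G/N\cong E_a$ with $C/N=M^a$ and $|a-L/6|\le\gamma^2L$, and every $G$-homomorphism $C\to M$ is trivial on $N$;
\item the chief factors inside $N$ of order greater than $2$ have total length at most $\gamma^2L$;
\item $d(K)\le200\gamma^2L$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l:stable}
There is $\varepsilon=\varepsilon(\gamma)>0$ with the following property. If every chief series of a perfect group $G$ of order at most $n$ has cost at least $(1/108-\varepsilon)L^3$, then $G$ has normal subgroups $N\le C$ satisfying~{\rm(1)} and~{\rm(2)} of Definition~$\ref{def:typical}$.
\end{lemma}
\begin{proof}
It suffices to consider a sequence of groups all of whose chief series have cost $(1/108-o(1))L^3$. By Lemma~\ref{l:cost}, there are $t=L/3+o(L)$ factors $\F_2$ and $j=L/6+o(L)$ factors isomorphic to one module, which we identify with $M$. The other factors have total length $o(L)$. Let $C:=\cent GM$, and let $N$ be the intersection of the kernels of the $G$-homomorphisms $C\to M$. As $h^2(T,M)=0$, we have $G/N\cong E_a$ for some $a\le j$. It remains to show that $j-a=o(L)$.

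Apply~\eqref{eq:step} to a chief series through $C$ and $N$. The terms in which $A$ or $B$ is neither $\F_2$ nor $M$ add up to $o(L^3)$, since each is at most $L\ell(A)\ell(B)$. For the other terms the series is not reordered.

If $A$ lies in $C/N$, then $R_A=E_i$ with $0\le i<a$. So $h^1(R_A,M)=2i+2$, and $h^1(R_A,M\otimes M)=O(1)$ by~\eqref{eq:A5}. If $A$ lies in $N$, then~\eqref{eq:lhs} gives $h^1(R_A,M)\le2a+2$ and $h^1(R_A,P)=o(L)$. The composition factors of $M\otimes M$ then give $h^1(R_A,M\otimes M)\le2a+o(L)$. So, up to $o(L^3)$, the cost is at most
$$a^2t+2a(j-a)t+a(j-a)^2=j^2t-(t-a)(j-a)^2.$$
Here $j^2t=(1/108+o(1))L^3$ and $t-a\ge L/6-o(L)$. Hence $j-a=o(L)$.
\end{proof}

\begin{proposition}\label{prop:typical}
There is $\varepsilon=\varepsilon(\gamma)>0$ such that at most $2^{(1/108-\varepsilon)L^3}$ perfect groups of order at most $n$ are not typical.
\end{proposition}
\begin{proof}
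We build a random group, starting from $Q_0=1$ and making every choice uniformly. Given $Q_{k-1}$, choose a positive integer $q\le n/|Q_{k-1}|$. If $q$ is a prime power, choose a simple $Q_{k-1}$-module $B_k$ of order $q$, then a class in $H^2(Q_{k-1},B_k)$, and let $Q_k$ be the resulting extension. Otherwise choose an extension $Q_k$ of $Q_{k-1}$ whose kernel $B_k$ has order $q$ and is a direct power of a non-abelian simple group. Stop if $q=1$ or if there is nothing to choose.

There are at most $n$ simple modules of order $q$. In the non-abelian case, (C) shows that there are at most $2L$ groups $B_k$ and that $|\Aut(B_k)|\le q^2L^{\log q}$. The extension is then determined by a homomorphism $Q_{k-1}\to\Out(B_k)$. As there are at most $L+1$ steps, a group with a chief series of cost $x$ is the outcome with probability at least $2^{-x-O(L^2\log L)}$. So at most $2^{x+o(L^3)}$ groups have a chief series of cost at most $x$. By Lemma~\ref{l:stable}, we may restrict to groups satisfying~(1) and~(2), and we use a chief series through $N$.

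Fix $a$, and consider the runs with $Q_{a+1}\cong E_a$. Let $b:=\lceil\gamma^2L\rceil$, and fix $b+2$ generators of the subgroup $E_b$ of $E_a$. At each later step, lift these elements by a rule depending only on the run so far. Let $S_k\le Q_k$ be the subgroup they generate. Call step $k$ a \emph{failure} if $|B_k|=2$ and $B_k\not\le S_k$. At a failure, the chosen class restricts to zero on $S_{k-1}$.

The restriction $H^2(E_a,\F_2)\to H^2(E_b,\F_2)$ is onto, because $E_b$ is a retract of $E_a$. By the five-term exact sequence, the inflation $H^2(E_b,\F_2)\to H^2(S_{k-1},\F_2)$ has kernel of dimension at most $L$. So the restriction from $Q_{k-1}$ to $S_{k-1}$ has rank at least $b^2-L$. Given the past, a failure therefore has probability at most $2^{L-b^2}$. The probability of at least $\gamma^2L$ failures is at most $2^{-(\gamma^6-o(1))L^3}$. By Lemma~\ref{l:cost}, such runs account for at most $2^{(1/108-\gamma^6+o(1))L^3}$ of our groups.

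For any other group, the final subgroup $S$ satisfies $|SN:S|\le2^{2\gamma^2L}$, by~(2). So $d(SN)\le3\gamma^2L+3$. The subgroup $K:=SN\cap C$ is the preimage of $M^b$. It is normal in $G$ and has index $60$ in $SN$, so it satisfies~(3).
\end{proof}

\section{Groups with trivial centre}\label{sec:centre}
If $G$ is typical, then $\Z G\le N$, and $G/\Z G$ is typical with the same parameter. By Gr\"un's lemma, $G/\Z G$ has trivial centre. A central factor of order $2$ offers about $2^{a^2}$ choices. We show that this rate is not attained when the centre is trivial.

\begin{lemma}\label{l:U}
Let $U$ be an $E_a$-module with no non-zero fixed points, and let $\delta$ be an integer with $\ell(U)<\delta+1$. Suppose that the composition factors of $U$ other than $\F_2$ have total length $\eta$. Then, for every integer $k$ with $1\le k\le\lceil2\delta/3\rceil$ and $k<a$,
$$h^2(E_a,U)\le a^2\delta-(a-k)^2k+O(ak\eta+k^2\delta+a\delta).$$
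\end{lemma}
\begin{proof}
The odd part of $U$ contributes $O(\delta)$, by~\eqref{eq:lhs} applied to $V$. So assume that $U$ is a $2$-group; then $\ell(U)\le\delta$. For a module $W$, let $\tau(W)$ be the number of composition factors $\F_2$ or $P$.

Choose a submodule $V_1\cong M^k$ of $V$ one simple summand at a time, making the fixed subgroup in $U$ smaller whenever this is possible. Then $\ell(U^{V_1})\le\delta-k$ or $U^{V_1}=U^V$. We claim that in both cases
\begin{equation}\label{eq:tau}
\tau(U^{V_1})\le\delta-k.
\end{equation}
Only the second case needs an argument. The function $h^1(T,-)-h^0(T,-)$ is subadditive, by the long exact sequence. It takes the values $-1,2,0$ on $\F_2,M,P$, and it is non-negative on $U^V$, which has no non-zero fixed points. So $U^V$ has at most two factors $\F_2$ for each factor $M$. As $M$ and $P$ have length $4$, we get $\tau(U^V)\le\lfloor\delta/3\rfloor\le\delta-k$.

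Now apply~\eqref{eq:lhs} to $V_1$, whose quotient is $E_{a-k}$. By~\eqref{eq:tau} and Lemma~\ref{l:Ea},
$$h^2(E_{a-k},U^{V_1})\le(a-k)^2(\delta-k)+O(a\delta).$$
The composition factors of $H^1(V_1,U)$ are among those of $\bigoplus_B\Hom(V_1,B)$, where $B$ runs over the composition factors of $U$. So $M$ occurs at most $k\delta+O(k\eta)$ times. As $\F_2$ and $P$ have no first cohomology,
$$h^1(E_{a-k},H^1(V_1,U))\le2(a-k+1)(k\delta+O(k\eta)).$$
Finally $h^2(V_1,U)=O(k^2\delta)$. Add the three estimates and use $(a-k)^2+2(a-k)k\le a^2$.
\end{proof}

\begin{definition}
The \emph{defect} of a typical group with trivial centre is $\delta:=\lfloor\ell(N)\rfloor$.
\end{definition}

If $\delta=0$, the group is $E_a$. Otherwise $\delta\ge4$. Indeed, if $1<|N|<16$, then a minimal normal subgroup inside $N$ is abelian and non-central, so the perfect group induced on it is $\SL_3(2)$. This is impossible, because $N$ is soluble and the quotient by $N$ is $E_a$.

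\begin{lemma}\label{l:J}
Let $Q$ be typical with trivial centre, parameter $a$ and defect $\delta>0$. Then $Q$ has a normal subgroup $J$ with $N\le J\le C$, $\ell(J)=O(\delta)$ and $d(J)=O(\gamma L)$. Moreover,
$$h^2(Q,\F_2)\le D_a+O(\gamma\delta L).$$
\end{lemma}
\begin{proof}
For any such $J$ we have $Q/J\cong E_{a'}$ for some $a'$. By~\eqref{eq:lhs} and~(A),
\begin{equation}\label{eq:rank}
h^2(Q,\F_2)\le D_{a'}+h^1\bigl(E_{a'},\Hom(J,\F_2)\bigr)+O(\gamma\delta L).
\end{equation}

\noindent\textsc{Case 1: }$\delta>\gamma L$.

\noindent Take $J:=K$. Then $\ell(J)\le\ell(N)+d(K)=O(\delta)$. The middle term of~\eqref{eq:rank} is at most $(a+2)d(K)=O(\gamma\delta L)$.

\smallskip
\noindent\textsc{Case 2: }$\delta\le\gamma L$.

\noindent Let $\Phi\le N$ be the subgroup generated by the squares in $C$. It is generated by the squares of at most $\delta$ elements. In the $\F_2T$-module $W:=C/\Phi$, these elements and $N/\Phi$ generate a submodule $W_0$ of dimension $O(\delta)$. The quotient $W/W_0$ is a sum of $a-O(\delta)$ copies of $M$, and $\Ext^1_T(M,W_0)$ has dimension $O(\delta)$. So $W$ has a submodule $W_2\cong M^{a'}$ with $W_2\cap W_0=0$ and $a'=a-O(\delta)$. As $W/W_0$ is semisimple, we can write $W=W_1\oplus W_2$ with $W_1\ge W_0$.

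Let $J$ be the preimage of $W_1$. Then $d(J)\le\ell(J)=O(\delta)$. The squares in $J$ generate $\Phi$, so $\Hom(J,\F_2)=W_1^*$, on which $C$ acts trivially. By Definition~\ref{def:typical}(1), $\Hom_T(W,M)$ has dimension $2a$. Hence $\Hom_T(W_1,M)$ has dimension $2(a-a')$, and
$$h^1(E_{a'},W_1^*)\le h^1(T,W_1^*)+\ell(\Hom_T(M^{a'},W_1^*))=O(\delta)+2a'(a-a').$$
Since $D_{a'}+2a'(a-a')\le D_a$, the result follows from~\eqref{eq:rank}.
\end{proof}

\begin{proposition}\label{prop:defect}
Let $\delta\ge4$ and $k:=\min\{\lceil2\delta/3\rceil,\lfloor\sqrt\gamma L\rfloor\}$. The number of typical groups with trivial centre, parameter $a$ and defect $\delta$ is at most
$$2^{a^2(\delta-k)+O(\sqrt\gamma\,kL^2)}.$$
\end{proposition}
\begin{proof}
As $\delta\le L$, we have $\delta=O(k/\sqrt\gamma)$. Let $Q$ be such a group, and take $J$ as in Lemma~\ref{l:J}. Then $Q/J\cong E_{a'}$ with $a-a'\le d(J)=O(\gamma L)$. By~(A), there are at most $2^{O(\gamma L\delta^2)}$ choices for $J$. There are at most $|J|^{d(J)(a+2)}=2^{O(\gamma\delta L^2)}$ choices for the homomorphism $E_{a'}\to\Out(J)$. Both exponents are $O(\sqrt\gamma\,kL^2)$. These data leave at most $|H^2(E_{a'},\Z J)|$ choices for the extension $Q$.

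Put $U:=\Z J\cap N$. The module $\Z J/U$ is a sum of $O(\delta)$ copies of $M$. So $h^2(E_{a'},\Z J)\le h^2(E_{a'},U)+O(\delta L)$, by Lemma~\ref{l:Ea}(2). The fixed points on $U$ lie in $\Z Q=1$. Thus Lemma~\ref{l:U} applies with $\eta\le\gamma^2L$. Since $k\le\sqrt\gamma L$, it gives $h^2(E_{a'},\Z J)\le a^2(\delta-k)+O(\sqrt\gamma\,kL^2)$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:structure} and~\ref{thm:count}}
Put
$$z_a:=m-4a,\qquad g_a:=z_a(D_a-z_a),\qquad t_a:=\frac1{|\Out(E_a)|}\gauss{D_a}{z_a}.$$
By~\eqref{eq:out}, the sum in Theorem~\ref{thm:count} is $\sum_at_a$. Write $a=m/6+s$. If $t_a\ne0$, then
$$\log t_a=g_a-2a^2-2a+O(1)=\frac{m^3}{108}-\frac{m^2}9-s^2(m+4s)+O(m(|s|+1)).$$
As $m+4s\ge m/3$, it follows that
\begin{equation}\label{eq:main}
\log\sum_at_a=\frac{m^3}{108}-\frac{m^2}9+O(m).
\end{equation}
Call a quantity \emph{negligible} if it is $O(2^{-cm^2})\sum_at_a$ for some $c>0$. The terms $t_a$ with $|a-L/6|>\gamma^2L$ have negligible sum. For all other $a$ we have $3a/2\le z_a\le3a$. So, by Proposition~\ref{prop:rigid},
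\begin{equation}\label{eq:good}
\sum_{|a-L/6|\le\gamma^2L}\mathbf e(E_a,z_a)\quad\text{differs from}\quad\sum_at_a\quad\text{by a negligible amount.}
\end{equation}

\begin{proof}[Proof of Theorem~$\ref{thm:structure}$]
The groups counted in~\eqref{eq:good} have the first three properties, and by Proposition~\ref{prop:rigid} all but a negligible number are rigid. We show that the number of other perfect groups $G$ of order at most $n$ is negligible. By Proposition~\ref{prop:typical} and~\eqref{eq:main}, we may assume that $G$ is typical, with parameter $a$.

Let $Q:=G/\Z G$ have defect $\delta$. Write $\Z G=C_2^z\times Y$, where $Y$ has no direct factor of order $2$, and put $y:=\lfloor\ell(Y)\rfloor$. From $|G|\le n$ we get
$$z+y+\delta\le z_a.$$
There are $2^{O(L)}$ choices for $a$, $\delta$, $z$ and $Y$, so we may fix them.

The Sylow $2$-subgroup of $Y$ has rank at most $y/2$. By Lemma~\ref{l:Ea}(3), $h^2(E_{a'},Y)\le(a^2+O(a))y/2$ for $1\le a'\le a$. If $\delta>0$, apply~\eqref{eq:lhs} and~(A) to the subgroup $J$ of Lemma~\ref{l:J}. This gives $h^2(Q,Y)\le h^2(Q/J,Y)+O(\gamma L^2)\ell(Y)$. So in either case $h^2(Q,Y)\le2a^2y/3$, provided $\gamma$ is small.

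The group $G$ is determined by $Q$ and an epimorphism $H_2(Q)\to C_2^z\times Y$. After applying automorphisms of $Q$ and of $C_2^z$, the first component is one of $\mathbf e(Q,z)$ fixed maps. Thus each $Q$ yields at most
\begin{equation}\label{eq:perQ}
\mathbf e(Q,z)\,2^{2a^2y/3}
\end{equation}
groups $G$. Note also that
\begin{equation}\label{eq:drop}
z(D_a-z)\le g_a-(z_a-z)(a^2-O(L)).
\end{equation}

\noindent\textsc{Case 1: }$\delta=0$.

\noindent Here $Q=E_a$. If $z=z_a$, then $Y=1$ and $G$ is counted in~\eqref{eq:good}. So let $z<z_a$. If $z\ge a$, then Proposition~\ref{prop:rigid}, \eqref{eq:perQ} and~\eqref{eq:drop} bound the number of groups by $t_a2^{-(z_a-z)(a^2/3-O(L))}$. If $z<a$, we use $\mathbf e(E_a,z)\le\gauss{D_a}z$ instead. This multiplies the bound by $2^{O(a^2)}$, but now $z_a-z\ge a/2$. Both bounds are negligible.

\smallskip
\noindent\textsc{Case 2: }$\delta\ge4$.

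\noindent Let $k$ be as in Proposition~\ref{prop:defect}, so that $k\ge3$ and $\delta=O(k/\sqrt\gamma)$. By Lemma~\ref{l:J},
$$\log\mathbf e(Q,z)\le z(D_a-z)+O(\gamma\delta L^2).$$
Combine this with Proposition~\ref{prop:defect}, \eqref{eq:perQ} and~\eqref{eq:drop}. The logarithm of the number of groups $G$ is at most
$$a^2(\delta-k)+g_a-(\delta+y)(a^2-O(L))+\tfrac23a^2y+O(\sqrt\gamma\,kL^2)\le g_a-a^2k+O(\sqrt\gamma\,kL^2).$$
For $\gamma$ small enough, this is at most $g_a-5a^2k/6\le g_a-5a^2/2$. As $\log t_a=g_a-2a^2-O(L)$, this case is negligible too.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:count}$]
The groups counted in~\eqref{eq:good} are pairwise non-isomorphic perfect groups of order at most $n$, and the preceding proof shows that the number of all others is negligible. This gives the asymptotic formula. The estimate for $\log\perf(n)$ follows from~\eqref{eq:main}.
\end{proof}

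\end{document}
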